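\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\Ker{\mathop{\rm {Ker}}\nolimits}
\def\Tr{\mathop{\rm {Tr}}\nolimits}
\def\rank{\mathop{\rm {rank}}\nolimits}
\def\diag{\mathop{\rm {diag}}\nolimits}

\begin{document}
\title{Relative position of five subspaces in a factor of type II$_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the continuous dimension in a factor of type II$_1$ obeys
every linear inequality that ordinary dimension obeys. For the subspaces
generated by four given ones the answer is yes, and all dimensions are
accounted for by the list of Gelfand and Ponomarev. For five the answer is no.
We construct an inequality which holds in every finite-dimensional vector
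space of characteristic zero, but fails for a transitive system of five
subspaces in a Connes embeddable II$_1$ factor. It also fails in every positive
characteristic. In particular, the analogue of the Connes embedding problem
for the rank metric on complex matrices has a negative solution.

\medskip\par\noindent
AMS SUBJECT CLASSIFICATION: 46L10, 46C07, 15A03, 16G20, 16E50.
\end{abstract}

\section{Introduction}

The first invariant in Jones's theory of subfactors \cite{J} is a ratio of
dimensions. Enomoto and Watatani \cite{EW} began a parallel theory for several
subspaces of a Hilbert space, in which the angles between the subspaces are
forgotten. Its finite-dimensional model is the classification of four subspaces
by Gelfand and Ponomarev \cite{GP}. There too the basic invariant, the defect
$\sum_i\dim E_i-2\dim H$, is a count of dimensions. In \cite{EW} the defect is
compared with the Jones index and is extended by means of the Fredholm index.
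It then takes values that are impossible in finite dimension.

In a factor of type II$_1$, the setting of Jones, dimensions can be counted
directly. So one can ask in a literal sense whether infinite dimension is
richer. Take $n$ subspaces in such a factor, form all the subspaces $t(E_1,\dots,E_n)$
obtained from them by joins and meets, and record their dimensions.
{\it Can these numbers always be approximated by the normalized dimensions
coming from $n$ subspaces of a finite-dimensional space?} Equivalently, does
every linear inequality between such dimensions pass from finite-dimensional
spaces to II$_1$ factors? This is the form that the Connes embedding problem
takes when the angles are forgotten.

There is good evidence for a positive answer. Ingleton's inequality \cite{I} and the inequalities
of Dougherty, Freiling and Zeger \cite{DFZ} are proved from the modular law and
the additivity of dimension, so they hold in every II$_1$ factor. So do all
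ortholattice identities valid in finite dimension, by Herrmann \cite{He}, and
the Horn inequalities, by Bercovici, Collins, Dykema, Li and Timotin \cite{BCDLT}.

We show that the answer is positive exactly when $n\le4$. For four subspaces,
every system in a II$_1$ factor has the same dimensions as a mixture of
systems from the list of Gelfand and Ponomarev (Theorem \ref{thm:four}).
Our main result concerns five subspaces.

\begin{thm}\label{thm:main}
There exist lattice polynomials $t_1,\dots,t_r$ in five variables and integers
$c_1,\dots,c_r$ such that the inequality
\[
\sum_{j=1}^r c_j\dim t_j(E_1,E_2,E_3,E_4,E_5)\ge0
\]
has the following properties.
\begin{enumerate}
\item It holds for any five subspaces of any finite-dimensional vector space
over a field of characteristic zero.
\item It fails for a transitive system of five subspaces in a Connes embeddable
factor of type II$_1$.
\item For every prime $\ell$, it fails for some five subspaces of a
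finite-dimensional vector space over $\mathbb F_\ell$.
\end{enumerate}
\end{thm}

Connes embeddable means embeddable in a tracial ultraproduct of matrix algebras.
Thus all joint moments of the five projections in (2) can be approximated by
matrices, and yet the dimensions cannot. In particular the phenomenon is different
from the failure of Connes embedding \cite{MIP}, which we do not use.
With more subspaces, the inequality can be written with dimensions of
sums only. It is then a linear rank inequality in the sense of \cite{DFZ}
(Corollary \ref{cor:sums}).

The approximation of rank functions by matrices has been studied by
Elek \cite{El} and Jaikin-Zapirain \cite{JZ}, and by Arzhantseva and P\u aunescu
\cite{AP} under the name of linear soficity. Algebras which are not linear sofic appear in \cite{AP},
and Greenfeld \cite{Gr} found stably finite ones. We know of no earlier example
inside a II$_1$ factor. We obtain a II$_1$ factor which has no unital ring homomorphism
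into a rank ultraproduct of matrix algebras of characteristic zero
(Corollary \ref{cor:rank}). As for (3), the Weyl algebra gives configurations which
exist in every positive characteristic and not in characteristic zero \cite{KPY}.
But its relation can be satisfied up to rank one in characteristic zero, so it gives no inequality.

The proof brings the forgotten angles back. We take a certain group $\Gamma$ and
complex matrices which satisfy finitely many of its relations up to errors of
small rank. The errors may have arbitrarily large norm. We prove that the matrices
nevertheless become almost unitary for suitable inner products. An automorphism of
$\mathbb C$ preserves ranks, so the same is true of all their Galois conjugates.
Hence no element of $\Gamma$ can act, even approximately, as a number which has a
conjugate outside the unit circle. On the other hand, in a II$_1$ factor a central
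element of $\Gamma$ can act as any number of modulus one.

Several ingredients are borrowed. The inner products are chosen as in Kempf--Ness
\cite{KN} and King \cite{Ki}. The passage from local to global estimates is Garland's
method \cite{Ga}, in the form used by \.Zuk \cite{Z} and, for nonpositively
curved targets, by Wang \cite{W}. The description of $\Gamma$ by three finite
subgroups is due to Ershov and Jaikin-Zapirain \cite{EJ}. Kazhdan groups with large
center were used in approximation problems by Thom \cite{T}, and Garland's method and central
extensions were combined in \cite{DGLT} for the Frobenius norm.
Galois conjugation of approximating matrices is familiar from \cite{DLMSY} and \cite{JZ}.
The new point is an inequality for three subspaces (Proposition \ref{prop:triangle}),
which makes Garland's method insensitive to errors of small rank. It measures the
distance from the relation $P_1+P_2+P_3=\frac32I$, a case of the sums of projections
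studied in \cite{KRS}.

Throughout, $\Tr$ is the unnormalized trace of matrices and $\|\cdot\|_2$ is the
corresponding Hilbert--Schmidt norm.

\section{dimensions in systems of $n$ subspaces}

Let $M\subset B(H)$ be a II$_1$ factor with trace $\tau$. A {\it subspace in $M$} is
the range $E$ of a projection $e\in M$, and $\dim E:=\tau(e)$. These subspaces form a
lattice under closed sum $\vee$ and intersection $\wedge$, and
\[
\dim(E\vee F)+\dim(E\wedge F)=\dim E+\dim F .
\]
A system $\mathcal S=(H;E_1,\dots,E_n)$ of subspaces in $M$ is {\it transitive} if
the scalars are the only elements of $M$ leaving every $E_i$ invariant.

\bigskip\noindent
{\bf Definition.} A {\it lattice polynomial} $t$ is an expression built from
variables and the constants $0,1$ by $\vee$ and $\wedge$. Its value on a system
$\mathcal S$ is a subspace $t(\mathcal S)$, where $1$ stands for the whole space.
A system $\mathcal S$ in $M$ is {\it approximable} if there are
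finite-dimensional complex systems $\mathcal S_\nu$, in spaces $H_\nu\neq0$, with
\[
\dim t(\mathcal S)=\lim_{\nu\to\infty}\frac{\dim t(\mathcal S_\nu)}{\dim H_\nu}
\quad\text{for every } t .
\]

A homogeneous linear inequality valid for all finite-dimensional complex systems
clearly holds for every approximable system. The converse follows from the
Hahn--Banach theorem, since direct sums make the set of limits convex.

For subspaces of a finite-dimensional vector space put
\[
\delta(E,F)=2\dim(E\vee F)-\dim E-\dim F .
\]
This is a metric. We use the same formula in $M$.

\begin{lemma}\label{lemma:Lipschitz}
For every lattice polynomial $t$ there is a constant $c_t$ such that
$\delta(t(E_1,\dots,E_n),t(F_1,\dots,F_n))\le c_t\sum_i\delta(E_i,F_i)$.
\end{lemma}
\begin{proof}
If $E\subset F$, then the codimensions of $E\vee G$ in $F\vee G$ and of
$E\wedge G$ in $F\wedge G$ are at most that of $E$ in $F$. For general $E,F$ we pass
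through $E\vee F$, and find that joining or meeting with $G$ does not increase
$\delta$. Now use induction on $t$.
\end{proof}

\section{systems of four subspaces}

The result of this section is a consequence of the known structure of tame quivers.
It is not used later. Compare Elek's results on string algebras \cite{El}.

We regard systems of four subspaces as representations $X=(X_0;X_1,\dots,X_4)$ of
the quiver with four arrows $i\to0$. Let $\mathcal C$ be the abelian category of
finitely presented functors on its finite-dimensional complex representations. An object
$F\in\mathcal C$ is the cokernel of a map $Hom(B,-)\to Hom(A,-)$. This formula
defines $F(X)$ for every representation $X$, and $F\mapsto F(X)$ is exact.
A nonnegative function on the objects of $\mathcal C$ is {\it additive} if it is
additive on short exact sequences. We need three facts.

\begin{enumerate}
\item[(a)] (Geigle \cite{Ge}) There are Serre subcategories
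$0=\mathcal C_{-1}\subset\mathcal C_0\subset\mathcal C_1\subset\mathcal C_2=\mathcal C$
such that each object of $\mathcal C_j$ has finite length in
$\mathcal C/\mathcal C_{j-1}$.
\item[(b)] (Crawley-Boevey \cite{CB1,CB2}) Every integer-valued additive function
is a finite sum of functions $\chi_Z(F)={\rm length}_{End(Z)}F(Z)$, where $Z$ is an
indecomposable representation of finite length over $End(Z)$.
\item[(c)] (Ringel \cite{R}, see also \cite{CB1}) Up to isomorphism, only one such $Z$ is
infinite-dimensional. It consists of the two axes, the diagonal and the graph of $s$ in
$\mathbb C(s)^2$, and $End(Z)=\mathbb C(s)$.
\end{enumerate}

\begin{thm}\label{thm:four}
Let $\mathcal S$ be a system of four subspaces in a II$_1$ factor $M$. Then there are
at most countably many finite-dimensional indecomposable systems $\mathcal T_j$ and
numbers $m_j>0$ such that
\[
\dim t(\mathcal S)=\sum_jm_j\dim t(\mathcal T_j)
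\]
for every lattice polynomial $t$. In particular $\mathcal S$ is approximable.
\end{thm}
\begin{proof}
Let $\mathcal U$ be the algebra of operators affiliated with $M$. It is von Neumann
regular, $e\mapsto e\,\mathcal U$ identifies the projection lattice of $M$ with the
lattice of principal right ideals, and $\tau$ extends to an additive dimension on
finitely generated projective $\mathcal U$-modules \cite[Chapter 8]{L}. Put
$X=(\mathcal U;e_1\mathcal U,\dots,e_4\mathcal U)$, where $e_i$ is the projection onto $E_i$.
By regularity each $F(X)$ is a
finitely generated projective right $\mathcal U$-module, and $\phi(F)=\dim F(X)$ is
additive. Applying $t$ to the images of the four arrows defines a functor
$F_t\in\mathcal C$, and $\phi(F_t)=\dim t(\mathcal S)$.

Let $\psi$ be an additive function vanishing on $\mathcal C_{j-1}$. It induces an additive function on
$\mathcal C/\mathcal C_{j-1}$. For a simple object $U$ of this quotient, let
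$\chi_U(F)$ be the supremum of the number of factors isomorphic to $U$ in a finite
filtration of $F$. By the Schreier refinement theorem, $\chi_U$ is additive and
$\sum_U\psi(U)\chi_U(F)\le\psi(F)$, with equality if $F$ has finite length. So
$\chi_U$ is finite whenever $\psi(U)>0$, and $\psi-\sum_U\psi(U)\chi_U$ is an additive
function vanishing on $\mathcal C_j$. Starting from $\phi$, three such steps exhaust
$\mathcal C$ by (a). By (b), $\phi$ is therefore a sum of positive multiples of functions $\chi_Z$.

If $Z$ is finite-dimensional, then $End(Z)$ is local with residue field $\mathbb C$,
so $\chi_Z(F_t)=\dim F_t(Z)$. Such a $Z$ is either a system of subspaces or has $Z_0=0$, and
in the second case it contributes nothing. The representation in (c) consists of four
pairwise complementary lines, so it gives the same numbers as four distinct lines in
$\mathbb C^2$. This proves the formula. The case $t=1$ shows that the sum is countable.
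Truncating it and replacing the $m_j$ by rational numbers, we approximate $\mathcal S$
by direct sums of the $\mathcal T_j$.
\end{proof}

\section{an inequality for three subspaces}

All spaces in this section are finite-dimensional Hilbert spaces.

\begin{lemma}\label{lemma:three}
Let $q_1,q_2,q_3$ be projections with sum $I$, and let $P_1,P_2,P_3$ be projections
with $q_kP_k=0$. Let $\Pi$ be the projection onto the sum of the ranges of the $P_k$, and put
$Z=P_1+P_2+P_3-\frac32\Pi$. Then
\[
\|P_3(q_1-q_2)P_3\|_2\le6\|ZP_3\|_2 .
\]
\end{lemma}
\begin{proof}
We have $(P_1+P_2)P_3=(Z+\frac12)P_3$. The contraction $B=P_2-P_1$ anticommutes with
$P_1+P_2-I$. Compressing this relation by $P_3$ gives
\[
P_3BP_3=P_3(BZ+ZB)P_3 ,
\]
so $\|P_3BP_3\|_2\le2\|ZP_3\|_2$. Since $q_1P_1=q_2P_2=0$,
\[
(q_1-q_2)(P_1+P_2)=q_1P_2-q_2P_1=(q_1+q_2)B .
\]
Compress by $P_3$ and use $P_3(q_1+q_2)=P_3$. We get
\[
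\tfrac12P_3(q_1-q_2)P_3=P_3BP_3-P_3(q_1-q_2)ZP_3 ,
\]
and the right side has norm at most $3\|ZP_3\|_2$.
\end{proof}

\noindent
{\bf Definition.} Let $a$ be an invertible map between $N$-dimensional Hilbert spaces,
with singular values $\sigma_1,\dots,\sigma_N$. Put
\[
X^+(a)=\frac{I-a^*a}{I+a^*a},\qquad X^-(a)=\frac{aa^*-I}{aa^*+I},\qquad
\varepsilon(a)=\sum_{k=1}^N\Big(\frac{\sigma_k^2-1}{\sigma_k^2+1}\Big)^2 .
\]
Thus $X^+(a)$ and $X^-(a)$ are self-adjoint contractions on the domain and on the range of $a$.
They satisfy $\|X^\pm(a)\|_2^2=\varepsilon(a)$ and $\Tr X^+(a)+\Tr X^-(a)=0$. The number
$\varepsilon(a)$ vanishes exactly when $a$ is unitary.

\medskip
In the rest of this section and in Sections 5 and 6, the index $i$ is read modulo $3$.

\begin{prop}\label{prop:triangle}
Let $V_0,V_1,V_2$ have dimension $N$, and let $a_i:V_{i+1}\to V_i$ be invertible. Then
\[
\sum_i\varepsilon(a_i)\le54\sum_i\Tr\big(X^+(a_{i-1})X^-(a_i)\big)
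+243\rank(a_0a_1a_2-I).
\]
\end{prop}
\begin{proof}
Denote the sum of traces by $b$ and the rank by $r$. In $V_0\oplus V_1\oplus V_2$
let $q_i$ be the projection onto $V_i$, and let $P_i$ be the projection onto
$W_i=\{\xi-a_i\xi\ ;\ \xi\in V_{i+1}\}$. Then $q_{i+2}P_i=0$, and the singular value
decomposition gives
\begin{equation}\label{eq:corners}
q_{i+1}P_iq_{i+1}=\tfrac12(q_{i+1}+X^+(a_i)),\qquad
q_iP_iq_i=\tfrac12(q_i+X^-(a_i)),
\end{equation}
as well as $\|P_i(q_i-q_{i+1})P_i\|_2^2=\varepsilon(a_i)$. Define $\Pi$ and $Z$ as in
Lemma \ref{lemma:three}. That lemma, applied three times, yields
\[
\sum_i\varepsilon(a_i)\le36\Tr\Big(Z^2\sum_iP_i\Big)\le108\|Z\|_2^2 .
\]

It remains to compute $\|Z\|_2^2$. A sum $\sum_i(\xi_{i+1}-a_i\xi_{i+1})$ vanishes
exactly when $\xi_i=a_i\xi_{i+1}$ for all $i$. The solutions correspond to the vectors
of $\Ker(a_0a_1a_2-I)$, so $\Tr\Pi=3N-(N-r)=2N+r$. Next,
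$\Tr(P_{i-1}P_i)=\Tr(q_iP_{i-1}q_iP_i)$. We insert (\ref{eq:corners}) and sum over $i$.
The terms linear in $X^\pm$ cancel, leaving
$\sum_i\Tr(P_{i-1}P_i)=\frac34N+\frac14b$. Therefore
\[
\|Z\|_2^2=3N+2\Big(\frac34N+\frac14b\Big)-9N+\frac94(2N+r)=\frac12b+\frac94r .
\qedhere
\]
\end{proof}

\section{a group generated by three finite subgroups}

Fix a prime $p>108^2$. Let $\mathcal N$ be the Heisenberg group of upper
unitriangular $3\times3$ integer matrices, with its standard generators $x,y$. The commutator
$z=[x,y]$ is central. In the group algebra $R=\mathbb F_p[\mathcal N]$ let $L$ be the
linear span of $1,x^{\pm1},y^{\pm1}$. Write $e_{jk}(a)\in GL_3(R)$ for the elementary matrices,
and put
\[
U_0=e_{12}(L),\quad U_1=e_{23}(L),\quad U_2=e_{31}(L),\quad
G_i=\langle U_i,U_{i+1}\rangle .
\]
Let $\Gamma$ be the group generated by $U_0,U_1,U_2$. For distinct $j,k,l$ we have
$[e_{jk}(a),e_{kl}(b)]=e_{jl}(ab)$. Hence each $G_i$ is a finite $p$-group in which
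commutators are central.

\begin{lemma}\label{lemma:center}
The group $\Gamma$ contains all elementary matrices over $R$, and it contains the
central element $\zeta=\diag(z,z,z)$. For every $m\ge1$ there is a finite quotient
$\Gamma_m$ of $\Gamma$ in which $\zeta$ has order $m$.
\end{lemma}
\begin{proof}
Since $1\in L$, the commutator formula gives $e_{jk}(L)\subset\Gamma$ for all
$j\ne k$. It also shows that the set of $a$ with $e_{jk}(a)\in\Gamma$ for all $j\ne k$ is a subring.
This subring contains $L$, so it is $R$. By Whitehead's lemma, $\Gamma$ contains
$\diag(x,x^{-1},1)$ and $\diag(y,1,y^{-1})$, and hence their commutator
$\diag(z,1,1)$. By symmetry $\zeta\in\Gamma$. To obtain $\Gamma_m$, replace $\mathcal N$
by the Heisenberg group over $\mathbb Z/m\mathbb Z$.
\end{proof}

The next lemma is from \cite{EJ}. We include its short proof.

\begin{lemma}\label{lemma:angle}
In a unitary representation $\pi$ of $G_i$, let $P$, $Q$ and $P_0$ be the projections onto
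the vectors fixed by $U_i$, $U_{i+1}$ and $G_i$. Then $\|PQ-P_0\|\le p^{-1/2}$.
\end{lemma}
\begin{proof}
We may assume that $\pi$ is irreducible. Then $\chi(u,v)=\pi([u,v])$ is a scalar
bicharacter on $U_i\times U_{i+1}$. If it is trivial, then $\pi$ is one-dimensional and
$PQ=P_0$. Otherwise $P_0=0$, and the subgroup of those $v$ with $\chi(\cdot,v)=1$ has
index at least $p$ in $U_{i+1}$. For every other $v$ we have $P\pi(v)P=0$, because
$P\pi(v)P=P\pi(uvu^{-1})P=\chi(u,v)P\pi(v)P$. Averaging over $v$ gives
$\|PQP\|\le1/p$.
\end{proof}

We now write down a finite system of equations. Put $S_i=G_iG_{i+1}$ and
$S=S_0\cup S_1\cup S_2$. A {\it triangle} is a triple
\[
(s_0,s_1,s_2)=(g_0^{-1}g_1,\ g_1^{-1}g_2,\ g_2^{-1}g_0),\qquad g_i\in G_i .
\]
Since $1\in G_i\subset S_i$, we can fix a factorization
$\zeta=w_0w_1\cdots w_{3l-1}$ with $w_j\in S_j$, the index of $S_j$ being read modulo $3$.
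For a family $A=(A(s))_{s\in S}$ of operators put
$A(w)=A(w_0)\cdots A(w_{3l-1})$. Finally let
\[
f(X)=X^4-X^3-X^2-X+1 .
\]
This polynomial is irreducible over $\mathbb Q$, since it is irreducible modulo $2$.
With $Y=X+X^{-1}$ we have $X^{-2}f(X)=Y^2-Y-3$. The roots of the quadratic are
$(1\pm\sqrt{13})/2$, one greater than $2$ and one in $(-2,2)$. Hence $f$ has a real root
$\beta>1$ and a root $\lambda$ with $|\lambda|=1$. Our equations are
\begin{equation}\label{eq:system}
A(s_0)A(s_1)A(s_2)=I\ \text{ for every triangle},\qquad f(A(w))=0 .
\end{equation}
If $\pi$ is a representation of $\Gamma$ with $f(\pi(\zeta))=0$, then $A=\pi|_S$ is a solution.

\section{recovering the angles from the ranks}

Let $A:S\to GL_N(\mathbb C)$ be an arbitrary map. Choose $g_i\in G_i$ independently and
uniformly at random, and let $(s_0,s_1,s_2)$ be the resulting triangle. Each $s_i$ is
uniform on $S_i$. Put $a_i=A(s_i)$ and
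\[
r(A)=\mathbb E\rank(a_0a_1a_2-I).
\]
Given three inner products on $\mathbb C^N$, call the resulting Hilbert spaces
$V_0,V_1,V_2$, and regard $a_i$ as a map $V_{i+1}\to V_i$. Define
\[
\mathcal E=\sum_i\mathbb E\,\varepsilon(a_i),\qquad
\mu_i=\mathbb E\,X^+(a_{i-1})+\mathbb E\,X^-(a_i)\in B(V_i).
\]
These depend on the inner products, while $r(A)$ does not.

\begin{lemma}\label{lemma:balance}
The infimum of $\sum_i\|\mu_i\|_2^2$ over all choices of the inner products is zero.
\end{lemma}
\begin{proof}
Consider the nonnegative quantity
\[
\Psi=\sum_i\mathbb E\log\prod_{k=1}^N\big(\sigma_k(a_i)+\sigma_k(a_i)^{-1}\big).
\]
Let $(b_k)$ be any basis of $V_{i+1}$, and let $\gamma$ denote the Gram determinant in
$V_0\oplus V_1\oplus V_2$. The product in the definition of $\Psi$ equals
\[
\gamma(b_k-a_ib_k)\,\gamma(b_k)^{-1/2}\,\gamma(a_ib_k)^{-1/2}.
\]
Replace the inner product $(\cdot|\cdot)$ by $(e^Y\cdot|\cdot)$, where
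$Y=Y_0\oplus Y_1\oplus Y_2$ is self-adjoint and $\|Y\|\le1$. With $P_i$ and $W_i$ as in
Proposition \ref{prop:triangle}, the logarithm of this product changes by
\[
\log\det(P_ie^Y|_{W_i})-\tfrac12\Tr Y_{i+1}-\tfrac12\Tr Y_i .
\]
The first term is at most $\Tr P_i(e^Y-I)\le\Tr P_i(Y+Y^2)$. So by (\ref{eq:corners}) the
change is at most
\[
\tfrac12\Tr(X^+(a_i)Y_{i+1})+\tfrac12\Tr(X^-(a_i)Y_i)+\|Y_{i+1}\|_2^2+\|Y_i\|_2^2 .
\]
Hence $\Psi$ changes by at most $\sum_i\big(\frac12\Tr(\mu_iY_i)+2\|Y_i\|_2^2\big)$.
Since $\|\mu_i\|\le2$, we may take $Y_i=-\mu_i/8$. Then $\Psi$ decreases by at least
$\frac1{32}\sum_i\|\mu_i\|_2^2$. If the infimum were positive, repeating this step would
make $\Psi$ negative.
\end{proof}

The following theorem says that the matrices $A(s)$ are almost unitary as soon as they
satisfy the triangle relations up to small rank. The constant does not depend on $N$ or on
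the size of the matrices' entries.

\begin{thm}\label{thm:unitary}
The infimum of $\mathcal E$ over all choices of the inner products is at most $486\,r(A)$.
\end{thm}
\begin{proof}
Fix the inner products and an index $i$. For $g\in G_i$ put
\[
\xi(g)=\mathbb E\,X^+(A(g_{i-1}^{-1}g)),\qquad
\eta(g)=\mathbb E\,X^-(A(g^{-1}g_{i+1})).
\]
These are functions from $G_i$ to the Hilbert--Schmidt operators on $V_i$. Since
$U_i\subset G_{i-1}$ and $U_{i+1}\subset G_{i+1}$, the function $\xi$ is invariant under
left translation by $U_i$, and $\eta$ is invariant under left translation by $U_{i+1}$. Given $g_i$,
the elements $s_{i-1}$ and $s_i$ are independent. Thus
\[
\mathbb E\Tr\big(X^+(a_{i-1})X^-(a_i)\big)=\mathbb E\Tr\big(\xi(g_i)\eta(g_i)\big).
\]
By Lemma \ref{lemma:angle} for the left regular representation, the right side is at most
\[
\Tr\big(\mathbb E\xi\cdot\mathbb E\eta\big)
+p^{-1/2}\big(\mathbb E\|\xi\|_2^2\big)^{1/2}\big(\mathbb E\|\eta\|_2^2\big)^{1/2}.
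\]
Here $\Tr(\mathbb E\xi\cdot\mathbb E\eta)\le\frac14\|\mathbb E\xi+\mathbb E\eta\|_2^2
=\frac14\|\mu_i\|_2^2$. By convexity,
$\mathbb E\|\xi\|_2^2\le\mathbb E\,\varepsilon(a_{i-1})$ and
$\mathbb E\|\eta\|_2^2\le\mathbb E\,\varepsilon(a_i)$. Summing over $i$, we obtain
\[
\sum_i\mathbb E\Tr\big(X^+(a_{i-1})X^-(a_i)\big)
\le\frac14\sum_i\|\mu_i\|_2^2+p^{-1/2}\mathcal E .
\]
Now take expectations in Proposition \ref{prop:triangle}. Since
$54p^{-1/2}\le\frac12$, the result is
\[
\mathcal E\le27\sum_i\|\mu_i\|_2^2+486\,r(A).
\]
Lemma \ref{lemma:balance} completes the proof.
\end{proof}

\begin{thm}\label{thm:rank}
There is a constant $c$ such that, for every field $k$ of characteristic zero, every $N$
and every map $A:S\to GL_N(k)$,
\[
N\le\rank f(A(w))+c\,r(A).
\]
\end{thm}
\begin{proof}
The entries generate a field which embeds in $\mathbb C$, so we may assume $k=\mathbb C$.

We first bound the eigenspace of $A(w)$ for $\beta$. Put $\rho=\beta^{1/(3l)}>1$ and
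$\kappa=(\rho^2+1)^2/(\rho^2-1)^2$. Choose any inner products. Let $n_j$ be the number of
singular values of $A(w_j):V_{j+1}\to V_j$ which are at least $\rho$. Then
\[
n_j\le\kappa\,\varepsilon(A(w_j))\le\kappa|S|\mathcal E .
\]
On a subspace of codimension $n_j$, the map $A(w_j)$ multiplies the norm of each nonzero vector by
less than $\rho$. Pull these subspaces back to $V_0$ through the factors of $A(w)$ and intersect
them. We get a subspace of codimension at most $\sum_jn_j$ whose nonzero vectors satisfy
$\|A(w)\xi\|<\beta\|\xi\|$. It meets $\Ker(A(w)-\beta)$ trivially. By Theorem
\ref{thm:unitary},
\begin{equation}\label{eq:eigen}
\dim\Ker(A(w)-\beta)\le c'\,r(A),\qquad c'=486\cdot3l\kappa|S| .
\end{equation}

Let $\alpha$ be any root of $f$. As $f$ is irreducible, some field automorphism of
$\mathbb C$ sends $\alpha$ to $\beta$. Applied to matrix entries, it preserves all ranks.
Hence (\ref{eq:eigen}), used for the conjugated family, shows that
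$\dim\Ker(A(w)-\alpha)\le c'\,r(A)$. The kernel of $f(A(w))$ is the direct sum of the four
eigenspaces, so $c=4c'$ works.
\end{proof}

\section{solutions in a II$_1$ factor and in positive characteristic}

By Theorem \ref{thm:rank}, the equations (\ref{eq:system}) cannot be solved even
approximately by matrices in characteristic zero. We now solve them exactly elsewhere.

\begin{prop}\label{prop:factor}
There is a Connes embeddable II$_1$ factor $M$ generated by unitaries $A(s)$, $s\in S$,
which satisfy (\ref{eq:system}).
\end{prop}
\begin{proof}
Choose $m$-th roots of unity $\lambda_m$ with $\lambda_m\to\lambda$. By Lemma
\ref{lemma:center} there is an irreducible unitary representation $\pi_m$ of $\Gamma_m$
with $\pi_m(\zeta)=\lambda_mI$. Indeed, any constituent of the representation induced from this
character of $\langle\zeta\rangle$ will do. The $\pi_m$ define a unitary representation $\pi$ of
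$\Gamma$ in the tracial ultraproduct of the corresponding matrix algebras, and
$\pi(\zeta)=\lambda I$. Put $A=\pi|_S$ and $M=\pi(\Gamma)''$. Then (\ref{eq:system}) holds.

The group generated by the elementary $3\times3$ matrices over a finitely generated unital ring
has property (T) \cite{EJ}. Apply this to the action of $\Gamma$ by conjugation on
matrices of trace zero, which has no fixed vectors by Schur's lemma. We get a constant $c_0$,
independent of $m$, with
\[
\|T\|_2\le c_0\max_{s\in S}\|\pi_m(s)T-T\pi_m(s)\|_2\qquad(\Tr T=0).
\]
So $\pi(\Gamma)$ has trivial commutant in the ultraproduct, and $M$ is a finite factor.
By Theorem \ref{thm:rank} it is not a matrix algebra.
\end{proof}

\begin{prop}\label{prop:prime}
For every prime $\ell$, the equations (\ref{eq:system}) have a solution by invertible
operators on a nonzero finite-dimensional vector space over $\mathbb F_\ell$.
\end{prop}
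\begin{proof}
Since $f(0)=1$, the element $X$ is a unit of the finite ring $\mathbb F_\ell[X]/(f)$.
So $f$ divides $X^m-1$ in $\mathbb F_\ell[X]$ for some $m\ge1$. The algebra $\mathbb F_\ell[\Gamma_m]$ is free
over its central subalgebra $\mathbb F_\ell[\zeta]\cong\mathbb F_\ell[X]/(X^m-1)$.
Hence $\mathbb F_\ell[\Gamma_m]/(f(\zeta))$ is nonzero. Let $\Gamma$ act on it by left
multiplication.
\end{proof}

\noindent
{\bf Definition.} Given fields $k_\nu$, integers $N_\nu\ge1$ and an ultrafilter $\omega$, the
{\it rank ultraproduct} is the quotient of $\prod_\nu M_{N_\nu}(k_\nu)$ by the ideal of all
$(T_\nu)$ with $\lim_\omega\rank(T_\nu)/N_\nu=0$.

\begin{cor}\label{cor:rank}
Let $M$ be as in Proposition \ref{prop:factor}. There is no unital ring homomorphism from $M$, or even from
its subring generated by the $A(s)^{\pm1}$, into a rank ultraproduct of matrix algebras over
fields of characteristic zero.
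\end{cor}
\begin{proof}
An invertible element of the rank ultraproduct is represented by matrices of corank
$o(N_\nu)$, and hence also by invertible matrices. The images of the $A(s)$ would therefore
give maps $A_\nu:S\to GL_{N_\nu}(k_\nu)$ for which $r(A_\nu)$ and $\rank f(A_\nu(w))$ are
$o(N_\nu)$ along $\omega$. This contradicts Theorem \ref{thm:rank}.
\end{proof}

\section{a non-approximable system of five subspaces}

It remains to express the equations (\ref{eq:system}) by subspaces. We use the classical
coordinates of von Staudt and von Neumann \cite{vN}.

Let $K$ be a finite-dimensional vector space, or a Hilbert space on which a II$_1$ factor acts.
In the second case all operators are taken from the factor. Write
$K^m=V_1\oplus\dots\oplus V_m$, and let $\xi_\alpha\in V_\alpha$ be the copy of $\xi\in K$.
For $\alpha\ne\beta$ and an operator $a$ on $K$ put
\[
W_{\alpha\beta}(a)=\{\xi_\alpha-(a\xi)_\beta\ ;\ \xi\in K\},\qquad
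D_{\alpha\beta}=W_{\alpha\beta}(I)=D_{\beta\alpha}.
\]
For distinct $\alpha,\beta,\gamma$ we have
\begin{equation}\label{eq:product}
W_{\alpha\gamma}(ba)=(W_{\alpha\beta}(a)\vee W_{\beta\gamma}(b))\wedge(V_\alpha\vee V_\gamma).
\end{equation}
Moreover
\begin{equation}\label{eq:sum}
W_{12}(a+b)=(J\vee J')\wedge(V_1\vee V_2),
\end{equation}
where
\begin{align*}
J&=(W_{12}(a)\vee V_3)\wedge(D_{13}\vee V_2)=\{\xi_1-(a\xi)_2-\xi_3\ ;\ \xi\in K\},\\
J'&=(W_{12}(b)\vee D_{13})\wedge(V_2\vee V_3)=\{\xi_3-(b\xi)_2\ ;\ \xi\in K\}.
\end{align*}
In the Hilbert space case all the sums in these formulas are already closed. Taking $a$ or $b$ to be $I$ in
(\ref{eq:product}), we can move an operator from one pair of indices to another.

For a family $A=(A(s))_{s\in S}$ of invertible operators on $K$, consider the system
\[
\mathcal F(A)=(K^3;\ V_1,V_2,V_3,D_{12},D_{23},\ W_{12}(A(s))\ (s\in S)).
\]
By (\ref{eq:product}) and (\ref{eq:sum}), for every nonzero noncommutative polynomial $g$ with
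nonnegative integer coefficients there is a lattice polynomial $t_g$, without constants and
independent of $K$ and $A$, such that $t_g(\mathcal F(A))=W_{12}(g(A))$.

Now let $V_1,V_2,V_3,D_{12},D_{23},W_s$ $(s\in S)$ be arbitrary subspaces. We consider the following
finite list of lattice equations.
\begin{enumerate}
\item[(i)] $V_1\wedge V_2=0$ and $(V_1\vee V_2)\wedge V_3=0$.
\item[(ii)] $W\wedge V_\alpha=W\wedge V_\beta=0$ and
$W\vee V_\alpha=W\vee V_\beta=V_\alpha\vee V_\beta$, where $(W,\alpha,\beta)$ is
$(D_{12},1,2)$, $(D_{23},2,3)$ or any $(W_s,1,2)$.
\item[(iii)] $t_g=t_{g'}$ for each equation in (\ref{eq:system}), after it has been written as $g=g'$ by
moving the negative terms to the other side.
\end{enumerate}
Let $\Delta$ be the sum of the $\delta$-distances between the two sides of these equations.
It is an integer linear combination of dimensions of lattice polynomials. If $A$ solves
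(\ref{eq:system}), then $\Delta=0$ for $\mathcal F(A)$.

\begin{lemma}\label{lemma:frame}
There is an integer $C$ such that $\dim V_1\le C\Delta$ for all subspaces
$V_1,V_2,V_3,D_{12},D_{23},W_s$ of a finite-dimensional vector space of characteristic zero.
\end{lemma}
\begin{proof}
Write $O(\Delta)$ for a quantity bounded in absolute value by a fixed multiple of $\Delta$. By (ii), all the
given subspaces have dimension $\dim V_1+O(\Delta)$. By (i), we can choose linearly independent
subspaces $V_\alpha'\subset V_\alpha$ of codimension $O(\Delta)$ and of a common dimension $N$.

Let $(W,\alpha,\beta)$ be as in (ii). Then $W\cap(V'_\alpha+V'_\beta)$ has codimension $O(\Delta)$ in $W$. It
contains a subspace of codimension $O(\Delta)$ which meets both $V'_\alpha$ and $V'_\beta$ trivially.
This subspace is the graph of an injective map from a subspace of $V'_\alpha$ to $V'_\beta$. Extend the map to a
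bijection $V'_\alpha\to V'_\beta$, and let $W'$ be its graph. Then $\delta(W,W')=O(\Delta)$.

Use $D_{12}'$ and $D_{23}'$ to identify $V_1',V_2',V_3'$ with one space. The new subspaces then form a
system $\mathcal F(A)$ inside $V_1'+V_2'+V_3'$, for some family $A$ of invertible $N\times N$ matrices. By Lemma
\ref{lemma:Lipschitz}, the two sides of each equation (iii) are at distance $O(\Delta)$ in this system.
Since
\[
\delta(W_{12}(a),W_{12}(b))=2\rank(a-b),
\]
both $r(A)$ and $\rank f(A(w))$ are $O(\Delta)$. Theorem \ref{thm:rank} gives $N=O(\Delta)$,
and so $\dim V_1=O(\Delta)$.
\end{proof}

We next generate $\mathcal F(A)$ from five subspaces. Enumerate the operators $A(s)$ as
$A_1,\dots,A_k$, where $k=|S|$. Define $\mathcal S(A)=(K^{2k};E_1,\dots,E_5)$ by
\[
E_1=\bigvee_{j=1}^kV_{2j-1},\qquad E_2=\bigvee_{j=1}^kV_{2j},\qquad
E_3=\bigvee_{j=1}^kD_{2j-1,2j},
\]
\[
E_4=\bigvee_{j=1}^{k-1}D_{2j,2j+1},\qquad
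E_5=\bigvee_{j=1}^kW_{2j-1,2j}(A_j).
\]
Up to signs, the first four subspaces form a multiple of the Gelfand--Ponomarev system denoted by
$\mathcal S_3(2k,-1)$ in \cite{EW}, with the last two interchanged.

\begin{lemma}\label{lemma:five}
Each of the subspaces $V_\alpha$, $D_{\alpha\beta}$ and $W_{12}(A_j)$ is the value on $\mathcal S(A)$
of a lattice polynomial, without constants, which does not depend on $K$ or $A$.
\end{lemma}
\begin{proof}
Put $O_j=V_1\vee V_3\vee\dots\vee V_{2j-1}$, so that $O_k=E_1$ and $O_1=V_1$. For $j\ge2$ we have
$(O_j\vee E_4)\wedge E_2=V_2\vee V_4\vee\dots\vee V_{2j-2}$. Joining this with $E_3$ and then meeting with $E_1$
gives $O_{j-1}$. Thus we obtain $V_1$. The other $V_\alpha$ follow from
\[
V_{2j}=(V_{2j-1}\vee E_3)\wedge E_2,\qquad V_{2j+1}=(V_{2j}\vee E_4)\wedge E_1 .
\]
Meeting $E_3,E_4,E_5$ with the subspaces $V_\alpha\vee V_{\alpha+1}$ gives all $D_{\alpha,\alpha+1}$ and
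all $W_{2j-1,2j}(A_j)$. The rest follows from (\ref{eq:product}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Substitute the polynomials of Lemma \ref{lemma:five} into $C\Delta-\dim V_1$. The result is an integer
linear combination $\Lambda$ of dimensions of lattice polynomials in five variables. By Lemma
\ref{lemma:frame}, $\Lambda\ge0$ in characteristic zero. This is (1).

If $K\ne0$ and $A$ solves (\ref{eq:system}), then $\Lambda(\mathcal S(A))=-\dim V_1<0$. Hence (3) follows from
Proposition \ref{prop:prime}. For (2), take $M$ and $A$ from Proposition \ref{prop:factor}, acting on
$K=L^2(M)$. Then $\mathcal S(A)$ is a system in the Connes embeddable II$_1$ factor $M_{2k}(M)$, and
$\Lambda(\mathcal S(A))=-1/(2k)$.

Finally, let $T\in M_{2k}(M)$ leave $E_1,\dots,E_5$ invariant. Then it leaves invariant all the subspaces in Lemma
\ref{lemma:five}. So $T=\diag(T_0,\dots,T_0)$, where $T_0\in M$ commutes with the unitaries $A_j$. These generate the
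factor $M$, and therefore $T$ is a scalar.
\end{proof}

\begin{cor}
Every system of $n$ subspaces in every II$_1$ factor is approximable if and only if $n\le4$.
\end{cor}
\begin{proof}
Combine Theorems \ref{thm:four} and \ref{thm:main}, adding zero subspaces when necessary.
\end{proof}

\begin{cor}\label{cor:sums}
For some $n$ there is an inequality
\[
\sum_{I\subset\{1,\dots,n\}}c_I\dim\bigvee_{i\in I}F_i\ge0
\]
with integer coefficients which holds in all finite-dimensional spaces of characteristic zero, but fails in
a Connes embeddable II$_1$ factor and in every positive characteristic.
\end{cor}
\begin{proof}
The constant $1$ does not occur in $\Lambda$. Introduce a subspace $F_t$ for each subexpression $t$ of the polynomials
in $\Lambda$, and let $\Lambda'$ be obtained from $\Lambda$ by replacing $\dim t$ with $\dim F_t$.
We attach a penalty to each $t$ other than a variable. For $t=0$ it is $\dim F_t$, and for $t=u\vee v$ it is
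$\delta(F_t,F_u\vee F_v)$. For $t=u\wedge v$ it is
\begin{align*}
&2\big(\dim(F_t\vee F_u)-\dim F_u\big)+2\big(\dim(F_t\vee F_v)-\dim F_v\big)\\
&\qquad+\dim F_u+\dim F_v-\dim(F_u\vee F_v)-\dim F_t .
\end{align*}
This last number is at least $\delta(F_t,F_u\wedge F_v)$, and it vanishes when $F_t=F_u\wedge F_v$.
The sum $\Theta$ of all the penalties involves only dimensions of joins.

By Lemma \ref{lemma:Lipschitz} and induction on $t$, there is an integer $C'$ such that $\Lambda'$ differs by at most
$C'\Theta$ from the value of $\Lambda$ on the five subspaces attached to the variables. So
$\Lambda'+C'\Theta\ge0$ in characteristic zero. In the counterexamples of Theorem \ref{thm:main} take
$F_t=t(\mathcal S(A))$. Then $\Theta=0$ and $\Lambda'=\Lambda<0$.
\end{proof}

\noindent
{\bf Remark.} No attempt has been made to keep the inequality short. We do not know whether an
inequality valid over {\it every} field can fail in a II$_1$ factor, or whether every system in the hyperfinite
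II$_1$ factor is approximable. Our argument concerns a quotient of a group algebra, and it does not produce
a group which fails to be linear sofic.

\end{document}
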